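# The Hardy–Littlewood–Sobolev inequality for all exponents: classification, nondegeneracy and sharp stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all positive continuous solutions of the critical Hardy–Littlewood–Sobolev system, in every dimension, for every order and all exponents, with no energy or decay assumption. In particular, the optimizers of the Hardy–Littlewood–Sobolev inequality are always unique up to symmetries. We also prove that they are nondegenerate and that the inequality is stable with the optimal exponent.

## 1. Introduction

Let $n\ge1$, $0<\alpha<n$ and $\lambda=n-\alpha$. Let $I=I_\alpha=(-\Delta)^{-\alpha/2}$ be convolution with $G(x)=\gamma|x|^{-\lambda}$. The Hardy–Littlewood–Sobolev (HLS) inequality, with sharp constant $S$, is
$$\|If\|_Q\le S\|f\|_P,\qquad 1<P<Q<\infty,\quad \tfrac1P-\tfrac1Q=\tfrac\alpha n. \tag{1.1}$$
All functions are real. With $p=1/(P-1)$ and $q=Q-1$, the Euler–Lagrange system is
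$$u=I(v^p),\qquad v=I(u^q),\qquad \tfrac1{p+1}+\tfrac1{q+1}=\tfrac{n-\alpha}n. \tag{1.2}$$
This is the integral form of the critical Lane–Emden system of order $\alpha$. A *solution* means a pair of positive continuous functions on $\mathbb R^n$ satisfying (1.2). Put $a=n/(q+1)$ and $b=n/(p+1)$, so that $a+b=\lambda$. Note that $pq>1$.

We use three known results, valid for all the parameters.

* (1.1) has a nonnegative, radially nonincreasing optimizer (Lieb [Lb]).
* A nontrivial nonnegative pair satisfying (1.2) with $u\in L^{q+1}_{\rm loc}$ is smooth (Hang [H, Proposition 2.2]).
* Normalized optimizing sequences for (1.1) are precompact in $L^P$ up to translations and dilations (Lions [Ls, Theorem 2.1]).

Fix a radially nonincreasing solution $(U,V)$ such that $V^p$ is an optimizer. The *bubbles* are the solutions
$$(U_{t,z},V_{t,z})(x)=\big(t^aU(t(x-z)),\ t^bV(t(x-z))\big),\qquad t>0,\ z\in\mathbb R^n.$$

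**Theorem 1 (classification).** *Every solution of (1.2) is a bubble. In particular, the optimizers of (1.1) are exactly the functions $cV_{t,z}^p$ with $c\ne0$.*

Some local hypothesis is necessary, since (1.2) has singular solutions $(c_1|x|^{-a},c_2|x|^{-b})$.

**Theorem 2 (nondegeneracy).** *Suppose that almost everywhere*
$$\phi=I(pV^{p-1}\psi),\qquad \psi=I(qU^{q-1}\phi),$$
*with absolutely convergent integrals. Then $(\phi,\psi)$ is a linear combination of $(aU+x\cdot\nabla U,\ bV+x\cdot\nabla V)$ and $(\partial_iU,\partial_iV)$, $1\le i\le n$.*

Let $\mathcal M$ be the set of optimizers of $L^P$ norm one. Write $f^{[s]}=|f|^s\operatorname{sgn}f$.

**Theorem 3 (stability).** *For $\|f\|_P=1$, the deficit $\delta(f)=1-\|If\|_Q/S$ satisfies*
$$\delta(f)\asymp\inf_{f_*\in\mathcal M}\|f^{[P/2]}-f_*^{[P/2]}\|_2^2,\qquad \delta(f)\ge c\inf_{f_*\in\mathcal M}\|f-f_*\|_P^{\max\{2,P\}},$$
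*with positive constants depending only on $n,\alpha,P$. The exponent $\max\{2,P\}$ cannot be lowered.*

Taking $f=(-\Delta)^{\alpha/2}w$ gives sharp stability for every Sobolev inequality $\|w\|_Q\le S\|(-\Delta)^{\alpha/2}w\|_P$. The constant $c$ is not explicit.

### Previous results

*Conformal cases.* Lieb [Lb] found the optimizers when $Q=P'$, $P=2$ or $Q=2$, and left the other cases open. For the conformally invariant scalar equation, classification is due to Caffarelli–Gidas–Spruck [CGS], Chen–Li–Ou [CLO] and Li [Li]. For its nondegeneracy see [DPS]. Stability in conformal cases was proved in [BE, CFW, C]. The exponent $\max\{2,P\}$ is the one found by Figalli–Zhang [FZ] for the inequality with $\|\nabla w\|_P$.

*The case $\alpha=2$.* Ground states are unique by Hulshof–van der Vorst [HV]. Kim–Pistoia [KP] proved nondegeneracy near two points of the critical hyperbola, and Frank–Kim–Pistoia [FKP] proved it on the whole hyperbola. Guo–Hu–Peng–Yuan [GHPY] recently proved Theorem 1 for $\alpha=2$. They build on OpenAI's proof of the subcritical Lane–Emden conjecture [O].

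*Other orders.* Hang [H] proved that finite-energy solutions are radial. Lu [Lu] recently classified finite-energy solutions for $2\le\alpha<n$, and proved nondegeneracy among radial functions in that range.

### What is new

Outside the conformal cases, the following are new, to our knowledge:

* uniqueness, even of optimizers, for $0<\alpha<2$, a range that contains everything in dimensions one and two;
* classification without finite energy, and full nondegeneracy, for every $\alpha\ne2$;
* sharp stability for every $\alpha$.

For $\alpha<2$ there is no ODE, and the total positivity used in [Lu] fails. Instead we compare radial functions with their weighted averages over balls. Lemma 3.3 shows that this comparison propagates through the system when one of the two solutions is an optimizer. Its linear counterpart, Lemma 4.2, gives a Perron–Frobenius theorem for the *second* radial eigenvalue, for all orders.

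The reduction to radial solutions in Sections 5 and 6 adapts to general $\alpha$ the interval method of [O] and the scheme of [GHPY]: isolation, a symmetry defect, and sublinear energy growth. No result of [O], [GHPY] or [Lu] is assumed.

## 2. Preliminaries

In Sections 2–6 we assume, by symmetry, that $p\le q$. Then $q>1$ and $a\le b$.

### Regularity and compactness

We use the standard local smoothing of Riesz potentials.

**(R)** Suppose $\int|f|(1+|y|)^{-\lambda}dy\le C$. A bound for $f$ in $L^t$, $L^\infty$ or $C^s$ on an open set gives an interior bound for $If$ in $L^{t_1}$, $C^\epsilon$ or $C^{s+\epsilon}$, respectively. Here $0\le 1/t-1/t_1<\alpha/n$ and $\epsilon=\min\{\alpha,1\}/2$.

On $B_1$, any solution satisfies $u\ge c\int_{B_1}v^p$ and $v\ge c\int_{B_1}u^q$. Since $pq>1$, both integrals are universally bounded. Scaling and dyadic summation give
$$\int_{B_r(x)}u^q\le Cr^a,\qquad \int_{|x-y|>r}G(x-y)u^q(y)\,dy\le Cr^{-b},\qquad \int_{B_2}v\le C. \tag{2.1}$$
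The same holds with $(u,q,a)$ and $(v,p,b)$ exchanged. By (R) and (2.1), a locally bounded sequence of solutions with $u_j(0)+v_j(0)\ge c>0$ has a subsequence converging in $C^\infty_{\rm loc}$ to a solution.

### Radial kernels

On a radial function times a spherical harmonic of degree $\ell$, the operator $I$ acts on the radial factor by $f\mapsto\int G_\ell(r,|y|)f(|y|)\,dy$. The kernels $G_\ell$ are symmetric. The classical hypergeometric formula for $G_0$, in Euler's integral form, is
$$G_0(r,\rho)=c\,r^{-\lambda}\int_0^1t^{\lambda/2-1}(1-t)^{\alpha/2-1}(1-t\rho^2/r^2)^{\alpha/2-1}dt\qquad(\rho<r).$$
It has two consequences.

**(K1)** If $\alpha\le2$, then $G_0$ is nondecreasing in the smaller of its two variables.

**(K2)** If $\alpha>2$, then $G_0\in C^1$, $|r\partial_rG_0|\le\lambda G_0$, and $\partial_r\log G_0(r,\rho)$ is strictly increasing in $\rho$.

For (K2), write $(r\rho)^{\lambda/2}G_0=k(\log(r/\rho))$, as in [Lu]. The formula shows that $k$ is a multiple of the convolution of $e^{-\lambda s/2}(1-e^{-2s})^{\alpha/2-1}1_{s>0}$ with its reflection. This factor is log-concave, bounded and in $W^{1,1}$. So $\log k$ is $C^1$ and concave, with asymptotic slopes $\pm\lambda/2$. On each half-line it is analytic and not affine, so it is strictly concave.

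For $\ell\ge1$ and $r\neq\rho$, the Funk–Hecke formula and one integration by parts give
$$G_\ell(r,\rho)=c\,r\rho\int_{-1}^1(r^2+\rho^2-2r\rho t)^{-\lambda/2-1}\,\frac{C^{n/2}_{\ell-1}(t)}{C^{n/2}_{\ell-1}(1)}\,(1-t^2)^{\frac{n-1}2}dt.$$
Here $C^{n/2}_j$ is the Gegenbauer polynomial and $c>0$ is independent of $\ell$. For $n=1$ only $\ell=0,1$ occur, and the formula is immediate. Hence
$$G_1(r,\rho)\ge c\,r\rho(r+\rho)^{-\lambda-2},\qquad |G_\ell|<G_1\quad(\ell\ge2). \tag{2.2}$$

Let $g>0$ be smooth and radially nonincreasing, with $w=Ig$ finite. Then
$$w(r)\asymp\int\frac{g(y)\,dy}{\max\{r,|y|\}^{\lambda}},\qquad \lim_{r\to\infty}r^\lambda w(r)=\gamma\int g\in(0,\infty], \tag{2.3}$$
$$-w'(r)\ge c_g\,r(1+r)^{-\lambda-2}. \tag{2.4}$$
For (2.3), split off the region $|x-y|<r/2$, which contributes at most $Cr^\alpha g(r/2)$. For (2.4), write $g=g_1+g_2$ with both terms nonnegative and radially nonincreasing, and $0\ne g_1\in C_c^\infty$. Then $Ig_2$ is nonincreasing, and (2.2) applies to $\nabla Ig_1=I\nabla g_1$. In particular, $w$ is strictly decreasing and $w''(0)<0$.

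### The optimizer

**Lemma 2.1.** *For some $\epsilon>0$,*
$$U^q\le C(1+r)^{-n-\epsilon},\qquad V\asymp(1+r)^{-\lambda},\qquad \frac{|U'|}U+\frac{|V'|}V\le\frac C{1+r}.$$

*Proof.* By monotonicity and finite energy, $\hat U(t)=e^{at}U(e^t)$ and $\hat V(t)=e^{bt}V(e^t)$ are bounded and tend to $0$ as $t\to\infty$. By (2.3), $\hat U\le Ce^{-a|\cdot|}*\hat V^p$ and $\hat V\le Ce^{-a|\cdot|}*\hat U^q$. So for some $\epsilon>0$,
$$\hat U(t)\le C\sup_se^{-\epsilon|t-s|}\hat U(s)^{pq}.$$
Let $W(t)=\sup_se^{-\epsilon|t-s|}\hat U(s)$. Since $C\hat U(s)^{pq-1}\le\frac12$ for large $s$, we obtain $W\le\max\{C'e^{-\epsilon t},W/2\}$. Thus $U=O(r^{-a-\epsilon})$.

Let $\epsilon_*$ be the supremum of such $\epsilon$, and suppose $q\epsilon_*\le a$. Then (2.3) gives $V=O(r^{-b-q\epsilon})$ for all $\epsilon<\epsilon_*$. Applying (2.3) again gives $\epsilon_*\ge\min\{pq\epsilon_*,b\}$. This forces $\epsilon_*\ge b>a/q$, a contradiction. So $q(a+\epsilon_*)>n$, which is the first claim. The second follows from (2.3).

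For $R\ge1$, the functions $U(R\,\cdot)/U(R)$ and $V(R\,\cdot)/V(R)$ are comparable to $1$ on $\{\frac12<|x|<2\}$, by (2.3). They solve (1.2) with the coefficients $R^\alpha V(R)^p/U(R)$ and $R^\alpha U(R)^q/V(R)$ in front of $I$. These coefficients are bounded, again by (2.3). Iterating (R) bounds the gradients on $|x|=1$ uniformly in $R$. ∎

Let $E=\int U^{q+1}=\int V^{p+1}$. Define probability measures and operators by
$$d\mu=\frac{U^{q+1}}E\,dx,\quad d\nu=\frac{V^{p+1}}E\,dx,\qquad Tk=\frac{I(V^pk)}U,\quad T^*h=\frac{I(U^qh)}V.$$
The operators are positive, fix constants, and satisfy $\int h\,Tk\,d\mu=\int k\,T^*h\,d\nu$. Hence they preserve means and contract every $L^s$ norm. Optimality of $V^p$, together with duality, says that
$$\|Tk\|_{L^{q+1}(\mu)}\le\|k\|_{L^{1+1/p}(\nu)},\qquad \|T^*h\|_{L^{p+1}(\nu)}\le\|h\|_{L^{1+1/q}(\mu)}. \tag{2.5}$$
For any solution $(u,v)$, the ratios $H=u/U$ and $K=v/V$ satisfy
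$$H=T(K^p),\qquad K=T^*(H^q).$$

The kernel of $T$ with respect to $\nu$ is $\kappa(x,y)=E\,G(x-y)/(U(x)V(y))$. For $s>1$ close to $1$, Lemma 2.1 gives
$$\sup_y\int\kappa(x,y)^sd\mu(x)=C\sup_yV(y)^{-s}\int\frac{U(x)^{q+1-s}}{|x-y|^{s\lambda}}\,dx<\infty. \tag{2.6}$$

## 3. Radial solutions

**Proposition 3.1.** *Every radially nonincreasing solution is a bubble.*

For a radial measure $\pi$, let $\langle F\rangle^\pi_r$ be the $\pi$-average of $F$ over $B_r$. For radial $F$, the derivative of this average has the sign of $F(r)-\langle F\rangle_r^\pi$.

### The case $\alpha\le2$

**Lemma 3.2.** *Let $\alpha\le2$. Let $w>0$ be continuous, radial and strictly decreasing. Let $d\in L^1(B_r)$ be radial, with $\int_{B_\rho}d\ge0$ for $\rho<r$ and $\int_{B_r}d=0$. Then*
$$I(1_{B_r}d/w)(x)\le0$$
*at every point with $|x|\ge r$ where the integral converges absolutely. The inequality is strict unless $d=0$.*

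*Proof.* By (K1), $\theta(\rho)=G_0(|x|,\rho)/w(\rho)$ is strictly increasing on $[0,r)$. By Fubini,
$$\int_{B_r}\theta(|y|)\,d(y)\,dy=-\int_0^r\Big(\int_{B_\rho}d\Big)\,d\theta(\rho).\qquad∎ \tag{3.1}$$

**Lemma 3.3 (comparison with the optimizer).** *Let $\alpha\le2$ and let $(u,v)$ be a radially nonincreasing solution. Suppose that $K$ is not constant and that $\langle K^{p+1}\rangle^\nu_r\le K(r)^{p+1}$ for all $r>0$. Then*
$$\langle H^{q+1}\rangle^\mu_r<H(r)^{q+1}\quad\text{for all }r>0,\qquad H''(0)>0.$$
*The same holds with $(K,p,\nu)$ and $(H,q,\mu)$ exchanged.*

*Proof.* Fix $r$ and define $m$ by $m^{p+1}=\langle K^{p+1}\rangle_r^\nu$. The averages of $K^{p+1}$ are nondecreasing, so $K\ge m$ outside $B_r$. Write $K^p=F_1+F_2$, where
$$F_1=K^p1_{B_r}+m^p1_{B_r^c},\qquad F_2=(K^p-m^p)1_{B_r^c}\ge0.$$

The function $d=(mV)^{p+1}-v^{p+1}$ satisfies the hypotheses of Lemma 3.2. Concavity of $t\mapsto t^{p/(p+1)}$ gives
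$$(mV)^p-v^p\le\frac p{p+1}\,\frac dv. \tag{3.2}$$
Since $U(m^p-TF_1)=I\big(1_{B_r}((mV)^p-v^p)\big)$, Lemma 3.2 yields
$$TF_1\ge m^p\quad\text{on }\{|x|\ge r\}.$$
This is strict unless $K=m$ on $B_r$.

On the other hand, $\|F_1\|_{L^{1+1/p}(\nu)}=m^p$, so (2.5) gives $\int(TF_1)^{q+1}d\mu\le m^{p(q+1)}$. Together the two bounds imply
$$\big(\langle(TF_1)^{q+1}\rangle^\mu_r\big)^{1/(q+1)}\le m^p\le TF_1(r).$$

By (K1), $I(V^pF_2)$ is nondecreasing on $[0,r]$. Since $U$ is strictly decreasing, $TF_2$ is strictly increasing there unless $F_2=0$. Thus
$$\big(\langle(TF_2)^{q+1}\rangle^\mu_r\big)^{1/(q+1)}\le TF_2(r).$$
Because $K$ is not constant, one of the last two displays is strict. Minkowski's inequality, applied to $H=TF_1+TF_2$, proves the first claim.

Next, $K\ge K(0)$. So $d_0=V^p(K^p-K(0)^p)$ is smooth, nonnegative, nonzero and $O(|x|^2)$ at $0$. Let $\chi_\epsilon$ be a standard cutoff to $B_\epsilon$. Then $\Delta I(\chi_\epsilon d_0)(0)=O(\epsilon^\alpha)$. Also $\Delta I((1-\chi_\epsilon)d_0)(0)\ge0$, because $\Delta G\ge0$ away from $0$. Hence $(Id_0)''(0)\ge0$. Since $H=K(0)^p+Id_0/U$, $Id_0(0)>0$ and $U''(0)<0$, we get $H''(0)>0$.

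The proof did not use $p\le q$, so the roles can be exchanged. ∎

*Proof of Proposition 3.1 for $\alpha\le2$.* Put
$$\Lambda(r)=\frac1{|B_r|\,v(r)^{p+1}}\int_{B_r}v^{p+1},$$
and define $\Lambda_*$ in the same way from $V$. Both exceed $1$, and
$$\Lambda(r)/\Lambda_*(r)=\langle K^{p+1}\rangle^\nu_r/K(r)^{p+1}.$$

As $r\to0$, we have $\Lambda-1\sim\frac{p+1}{n+2}\frac{|v''(0)|}{v(0)}r^2$, and likewise for $\Lambda_*$. As $r\to\infty$, we have $\Lambda_*\sim cr^\sigma$ with $\sigma=(p+1)\lambda-n>0$. The ratio $\Lambda/\Lambda_*$ has a finite limit at infinity:

* If $u^q\in L^1$, then $K(\infty)=\int u^q/\int U^q$ by (2.3). The limit is $\big(\|K\|_{L^{p+1}(\nu)}/K(\infty)\big)^{p+1}$.
* Otherwise (2.3) gives $K(r)\to\infty$ and $K(\rho)\le CK(r)$ for $\rho\le r$. The limit is $0$ by dominated convergence.

Therefore
$$\Theta(t,r)=\frac{\Lambda(r)-1}{\Lambda_*(tr)-1}$$
extends continuously to $(0,\infty)\times[0,\infty]$. Since $\Lambda_*-1\asymp r^2(1+r)^{\sigma-2}$, the continuous function $\max_r\Theta(t,r)$ tends to $\infty$ as $t\to0$ and to $0$ as $t\to\infty$. So it equals $1$ for some $t$. Replacing $(U,V)$ by its dilate, we may assume $\max_r\Theta(1,r)=1$.

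Suppose $K$ is not constant. Two applications of Lemma 3.3 give $\Theta(1,r)<1$ for $0<r<\infty$. They also give $K''(0)>0$, which means $\Theta(1,0)<1$.

If $u^q\notin L^1$, then $\Theta(1,\infty)=0$. If $u^q\in L^1$, then $K$ and $H$ are bounded above and below by positive constants. Put $m=\|H\|_{L^{q+1}(\mu)}$. The function $d=(mU)^{q+1}-u^{q+1}$ has positive integral over every $B_\rho$ and total integral zero. Formula (3.1), with $r=\infty$ and $\theta=1/u$, gives $\int d/u<0$. As in (3.2), it follows that $\int u^q>m^q\int U^q$. By (2.5),
$$K(\infty)>m^q\ge\|T^*(H^q)\|_{L^{p+1}(\nu)}=\|K\|_{L^{p+1}(\nu)}.$$
So $\Theta(1,\infty)<1$ in both cases, contradicting $\max_r\Theta(1,r)=1$.

Thus $K$ is constant. Then $K=K^{pq}$, so $K=H=1$. ∎

### The case $\alpha>2$

Here we compare dilates by total positivity, as in [Lu], but without assuming finite energy. Put $K_t=v/V_{t,0}$ and $H_t=u/U_{t,0}$. Suppose that $K_t\not\equiv1$ for every $t$.

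First, $K_t-1$ takes both signs. Indeed, if $K_t\ge1$, then $H_t>1$, $K_t>1$ and $K_t(\infty)>1$. So $\inf K_t>1$, contradicting $\inf K_t\ge(\inf K_t)^{pq}$. The case $K_t\le1$ is excluded in the same way. It follows that $H_t-1$ also takes both signs.

Let $\mathcal T$ be the set of $t$ for which there is $R$ with $K_t\le1$ on $(0,R)$ and $K_t\ge1$ on $(R,\infty)$. This set is closed. It omits small $t$, since then $K_t(0)>1$.

It contains large $t$. Indeed, fix a small $r_0$. For large $t$, (2.4) gives
$$-rV_{t,0}'/V_{t,0}\ge c\min\{tr,1\}^2>-rv'/v\quad\text{on }(0,r_0],$$
so $K_t$ increases there. On $[r_0,\infty)$ we have $V_{t,0}\le Ct^{-a}r^{-\lambda}<v$.

Finally, $\mathcal T$ is open. Let $t\in\mathcal T$; we may take $t=1$. By (K2),
$$\frac d{dr}\,\frac{(u-U)(r)}{G_0(r,R)}=\int\partial_r\Big(\frac{G_0(r,|y|)}{G_0(r,R)}\Big)(v^p-V^p)\,dy>0.$$
So $u-U$ changes sign once, from negative to positive, at some $R'$. In the same way, $(v-V)/G_0(\cdot,R')$ has positive derivative. Hence $K_1(0)<1<K_1(\infty)$, and $K_1-1$ has exactly one zero, which is simple. These properties persist for $t$ near $1$, since $V_{t,0}/V\to1$ uniformly and in $C^1_{\rm loc}$.

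This contradicts the connectedness of $(0,\infty)$ and completes the proof of Proposition 3.1. ∎

## 4. Nondegeneracy

Put $k_0=b+x\cdot\nabla V/V$ and $k_i=\partial_iV/V$. Define $h_0,\dots,h_n$ in the same way from $a$ and $U$. These functions are bounded by Lemma 2.1. Differentiating the family of bubbles gives
$$h_i=pTk_i,\qquad k_i=qT^*h_i. \tag{4.1}$$
Since $pq\ne1$, they all have mean zero.

**Proposition 4.1.** *There is $\vartheta<1$ such that*
$$\|Tk\|_{L^2(\mu)}\le\vartheta(pq)^{-1/2}\|k\|_{L^2(\nu)}\quad\text{whenever }k\perp1,k_0,\dots,k_n.$$

By (4.1), this is equivalent to the corresponding statement for $T^*$. It therefore holds for $p>q$ as well.

For a radial probability measure $\pi$ with positive density, define on radial functions
$$D_\pi k(r)=\langle k\rangle^\pi_r-k(r).$$
In the variable $s=\pi(B_r)$ we have $D_\pi=\mathcal H-1$, where $\mathcal Hk(s)=s^{-1}\int_0^sk$ is Hardy's operator on $L^2(0,1)$. Both $\mathcal H\mathcal H^*$ and $\mathcal H+\mathcal H^*$ have kernel $1/\max\{s,s'\}$, while $\mathcal H^*\mathcal H$ has kernel $1/\max\{s,s'\}-1$. So $D_\pi$ is unitary from the mean-zero radial functions in $L^2(\pi)$ onto all radial functions in $L^2(\pi)$. This fact is classical [BHS].

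**Lemma 4.2.** *Let $0<\beta\le2$ and $\beta<n$. Let $f,g>0$ be radial, with $I_\beta f$ and $I_\beta g$ continuous and strictly decreasing. Suppose that $\pi=fI_\beta g$ and $\pi'=gI_\beta f$ are probability densities, and put $Wk=I_\beta(fk)/I_\beta f$. If $k\in L^2(\pi)$ is radial and nonconstant, and $D_\pi k\ge0$, then $D_{\pi'}Wk>0$ almost everywhere.*

*Proof.* The operator $W$ fixes constants and preserves means. Take $r$ with $W|k|(r)<\infty$, which holds for almost every $r$. Put
$$m=\langle k\rangle_r^\pi,\qquad k^{\rm in}=(k-m)1_{B_r},\qquad k^{\rm out}=(k-m)1_{B_r^c}.$$
The averages of $k$ are nonincreasing. So $k^{\rm out}\le0$, and Lemma 3.2 applies with $d=k^{\rm in}\pi$ and $w=I_\beta g$. It gives $Wk^{\rm in}\le0$ on $\{|x|\ge r\}$. Since $Wk^{\rm in}$ has mean zero,
$$\langle Wk^{\rm in}\rangle^{\pi'}_r\ge0\ge Wk^{\rm in}(r).$$
The last inequality is strict unless $k^{\rm in}=0$.

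By (K1), $Wk^{\rm out}$ is strictly decreasing on $[0,r]$ unless $k^{\rm out}=0$. So $D_{\pi'}Wk^{\rm out}(r)\ge0$, strictly unless $k^{\rm out}=0$. Adding the two contributions proves the lemma. ∎

*Proof of Proposition 4.1.* The operator $T$ is compact on $L^2$. Indeed, the kernel $\min\{\kappa,N\}$ is Hilbert–Schmidt. By (2.6) and Schur's test, the remainder has norm $O(N^{(1-s)/2})$.

Expand (2.5) to second order at $1+\epsilon k$, for bounded $k$ of mean zero. This shows that
$$\|Tk\|_2\le(pq)^{-1/2}\|k\|_2$$
for all $k$ of mean zero. By compactness, it suffices to show that equality holds only on the span of $k_0,\dots,k_n$. We treat each degree $\ell$ of spherical harmonics separately, and write $T_\ell$ for the action on radial factors.

We use the Perron–Frobenius theorem in the following form. If a compact operator $A$ between $L^2$ spaces maps nonzero nonnegative functions to functions that are positive almost everywhere, then the largest eigenvalue of $A^*A$ is simple.

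For $\ell=1$ the kernel is positive. So equality holds only for radial factors proportional to $V'/V$. For $\ell\ge2$ and $k\ne0$, (2.2) gives $|T_\ell k|<T_1|k|$, so equality is impossible.

For $\ell=0$, choose an integer $N$ with $\beta=\alpha/N\le2$. For $0\le j\le N$ put
$$f_j=I_{j\beta}(V^p),\qquad g_j=E^{-1}I_{(N-j)\beta}(U^q),\qquad \pi_j=f_jg_j,$$
where $I_0$ is the identity. These functions are strictly decreasing by (2.4). By the semigroup property of Riesz potentials, each $\pi_j$ is a probability density, $\pi_0=\nu$, $\pi_N=\mu$, and
$$T=W_{N-1}\cdots W_0,\qquad W_jk=I_\beta(f_jk)/f_{j+1}.$$
Lemma 4.2 applies to each $W_j$, with $(f,g)=(f_j,g_{j+1})$. Hence $A=D_\mu TD_\nu^{-1}$ satisfies the hypothesis of the Perron–Frobenius theorem. Since $D_\mu$ and $D_\nu$ are unitary, equality for mean-zero radial functions holds only on the span of $k_0$. ∎

*Proof of Theorem 2.* Absolute convergence at one point gives $\int V^{p-1}|\psi|(1+|y|)^{-\lambda}dy<\infty$. By Lemma 2.1, this says that $k=\psi/V\in L^1(\nu)$. The equations give $k=pq\,T^*Tk$, so $k$ has mean zero.

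By (2.6) and interpolation, $T$ maps $L^t$ to $L^{st}$ for all $t\ge1$. Finitely many iterations give $k\in L^2(\nu)$. Proposition 4.1 now gives $k=\sum c_ik_i$, and then $\phi/U=pTk=\sum c_ih_i$. ∎

## 5. Bubbles are isolated

**Proposition 5.1.** *If solutions $(u_j,v_j)$ converge to a bubble in $C^\infty_{\rm loc}$, then they are bubbles for all large $j$.*

*Proof.* Suppose that none of them is a bubble, and that the limit is $(U,V)$. The function $u_j$ has a local maximum point tending to $0$. After translations and dilations tending to the identity, we may assume $u_j(0)=U(0)$ and $\nabla u_j(0)=0$.

Put $H_j=u_j/U$ and $K_j=v_j/V$. By (2.6), we can fix $R$ with $T^*1_{B_R^c}\le1/(2q^2)$. Let
$$\epsilon_j=\sup_{B_R}\big(|H_j-1|+|K_j-1|\big).$$
Both $1-t^p$ and $1-t^q$ are at most $q(1-t)_+$. The equations therefore give
$$\sup(1-H_j)_+\le q\sup(1-K_j)_+,\qquad \sup(1-K_j)_+\le q\epsilon_j+\tfrac1{2q}\sup(1-H_j)_+.$$
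Hence $H_j,K_j\ge1-C\epsilon_j$ on all of $\mathbb R^n$. Evaluating the equations at $0$ then gives
$$\int\big(|v_j^p-V^p|+|u_j^q-U^q|\big)\,G\,dy\le C\epsilon_j. \tag{5.1}$$
In particular $\epsilon_j>0$.

The pair $(u_j-U,\,v_j-V)/\epsilon_j$ solves a linear integral system whose coefficients converge in $C^\infty_{\rm loc}$ to $pV^{p-1}$ and $qU^{q-1}$. By (5.1) and (R), a subsequence converges in $C^1_{\rm loc}$ to some $(\phi,\psi)\ne(0,0)$, with $\phi(0)=0$ and $\nabla\phi(0)=0$.

For fixed $x$ we have $G(x-y)-G(y)=O(G(y)/|y|)$ as $|y|\to\infty$. By (5.1), we can therefore pass to the limit up to additive constants:
$$\phi=I(pV^{p-1}\psi)+c_1,\qquad \psi=I(qU^{q-1}\phi)+c_2.$$
By Fatou's lemma the integrals converge absolutely. Fatou's lemma and the lower bounds for $H_j,K_j$ also give $c_1,c_2\ge0$.

The functions $h=\phi/U$ and $k=\psi/V$ are bounded below and satisfy
$$h=pTk+c_1/U,\qquad k=qT^*h+c_2/V.$$
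As in the proof of Theorem 2, $k\in L^1(\nu)$. Integrating the second equation shows that $h\in L^1(\mu)$ and $c_2V^p\in L^1(dx)$.

Integrate the first equation against $qh_0\,d\mu$ and the second against $pk_0\,d\nu$, and add. By (4.1) and an integration by parts,
$$0=q\int c_1h_0U^q+p\int c_2k_0V^p=-a\int c_1U^q-b\int c_2V^p.$$
So $c_1=c_2=0$, and Theorem 2 applies. Since $\phi(0)=0$, $\nabla\phi(0)=0$ and $U''(0)\ne0$, it gives $(\phi,\psi)=(0,0)$. This is a contradiction. ∎

## 6. Proof of Theorem 1

Let $(u,v)$ be any solution. Put $f=v^p$, $g=u^q$ and $\mathcal E(R)=\int_{B_R}(u^{q+1}+v^{p+1})$. Write $\mathbb E_e$ for the average over unit vectors $e$.

### Chords and the defect

Given $e$, an *$f$-chord of level $s>0$* is a connected component $X$ of $\{f>s\}\cap(z+\mathbb Re)$, where $z\in e^\perp$. Write $\sum_X$ for summation over components followed by integration in $z$ and $s$. Thus
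$$\sum_X\int_X\varphi(x,s)=\int_{\mathbb R^n}\int_0^{f(x)}\varphi(x,s)\,ds\,dx.$$
Define $g$-chords $Y$ of level $t$ in the same way.

Let $f_{e,\ell}(x)$ be the measure of the set of levels $s<f(x)$ whose chord through $x$ is longer than $\ell$. For every $0<\rho<\ell/2$ we have $f_{e,\ell}(x)\le f(x+\rho e)+f(x-\rho e)$. Averaging and using (2.1) gives
$$\mathbb E_ef_{e,\ell}(x)\le C\ell^{b-n},\qquad \mathbb E_eg_{e,\ell}(x)\le C\ell^{a-n}. \tag{6.1}$$
So for almost every $e$, almost all chords are bounded. We consider only such $e$ and only bounded chords.

Let $x_\pm$ and $y_\pm$ be the endpoints of $X$ and $Y$, ordered along $e$. Let $m_X,m_Y$ be the $e$-coordinates of their midpoints. Put $\Gamma_Y(x)=\int_YG(x-y)$, and define $\Gamma_X$ likewise. The quantities below are finite for almost every pair: if $n\ge2$ the two lines are distinct, and if $n=1$ then $G$ is locally integrable. System (1.2), evaluated at the endpoints, reads
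$$\sum_Y\Gamma_Y(x_\pm)=s^{1/p},\qquad \sum_X\Gamma_X(y_\pm)=t^{1/q}. \tag{6.2}$$

Define
$$F(X,Y)=\Gamma_Y(x_-)-\Gamma_Y(x_+)=\Gamma_X(y_+)-\Gamma_X(y_-).$$
On the line containing $X$, the function $\Gamma_Y$ is symmetric and strictly decreasing about the coordinate $m_Y$. Hence $F$ has exactly the sign of $m_X-m_Y$.

Put $Z(X,Y)=\frac{|X|}2\big(\Gamma_Y(x_+)+\Gamma_Y(x_-)\big)$. Differentiating $\int_X\int_YG$ under dilation of the $e$-coordinate gives
$$(m_X-m_Y)F=Z(X,Y)+Z(Y,X)-\int_X\int_YG^e(x-y), \tag{6.3}$$
where $G^e(z)=\big(2-\lambda(z\cdot e)^2/|z|^2\big)G(z)$. Criticality says exactly that
$$\mathbb E_eG^e=\Big(\frac p{p+1}+\frac q{q+1}\Big)G. \tag{6.4}$$

The *defect* in an open set $\Omega$ is
$$\mathcal D(\Omega)=\mathbb E_e\sum_{\overline X,\overline Y\subset\Omega}(m_X-m_Y)F(X,Y)\ge0.$$
It is superadditive on disjoint sets. It is invariant when the solution and the set are translated or dilated together.

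**Lemma 6.1.** *If $\mathcal D(\mathbb R^n)=0$, then $(u,v)$ is a bubble.*

*Proof.* For almost every $e$, almost all chords of both kinds have the same midpoint coordinate $\tau(e)$. Then $f$ and $g$ are symmetric about $\{x\cdot e=\tau(e)\}$ and nonincreasing away from it.

Choose an orthonormal frame of such directions. Then $f$ is invariant under the point reflection in the intersection $x_0$ of their hyperplanes. This reflection permutes the chords in any direction, so $\tau(e)=x_0\cdot e$ for almost every $e$. By continuity, $f$ and $g$ are radially nonincreasing about $x_0$. Apply Proposition 3.1. ∎

**Lemma 6.2.** *We have $\mathcal D(B_R)\le C(1+\mathcal E(2R))^{n/(n+1)}$.*

*Proof.* By scaling, take $R=1$. Put
$$\eta(x)=\min\{1,(2-|x|)_+\},\qquad \eta_X=\inf_X\eta,\qquad \omega=\min\{\eta_X,\eta_Y\}.$$
By (6.2),
$$\sum_{X,Y}\omega Z(X,Y)\le\sum_X\eta_X|X|s^{1/p}\le\frac p{p+1}\iint\eta(x)f(x)g(y)G(x-y).$$
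The analogous bound holds for $Z(Y,X)$, with $\frac q{q+1}$ and $\eta(y)$.

Multiply (6.3) by $\omega$, sum, and average over $e$. If the weights $\eta(x)$, $\eta(y)$ and $\omega$ were all replaced by $\min\{\eta(x),\eta(y)\}$, the right side would vanish by (6.4). For $x\in X$, $y\in Y$ and $0<\ell\le1$, each replacement changes the weight by at most
$$1_{B_2}(x)\big(\ell+1_{|X|>\ell}+1_{|x-y|>\ell}\big)+1_{B_2}(y)\big(\ell+1_{|Y|>\ell}+1_{|x-y|>\ell}\big).$$
Since $|G^e|\le CG$, (2.1) and (6.1) give
$$\mathcal D(B_1)\le C\ell\,\mathcal E(2)+C\int_{B_2}\big(v\ell^{b-n}+u\ell^{a-n}+f\ell^{-b}+g\ell^{-a}\big)\le C\ell\,\mathcal E(2)+C\ell^{-n}.$$
Choose $\ell=(1+\mathcal E(2))^{-1/(n+1)}$. ∎

**Lemma 6.3.** *If $\mathcal E(R)=o(R)$, then $(u,v)$ is a bubble.*

*Proof.* Fix $e$, and define $\eta_X$ and $\omega$ using $\eta(\cdot/R)$. By (6.2), $\sum_YF=0$ and $\sum_Y|F|\le2s^{1/p}$ for each $X$. The symmetric statements hold for each $Y$. Counting endpoints with the area formula gives
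$$\sum_X\eta_Xs^{1/p}\le\int_{B_{2R}}v|\partial_ef|<\infty,$$
and similarly for $Y$. By Fubini, $\sum_{X,Y}(\eta_X\tanh m_X-\eta_Y\tanh m_Y)F=0$. Therefore
$$\sum_{X,Y}\omega\,(\tanh m_X-\tanh m_Y)F\le\sum_{X,Y}|\eta_X-\eta_Y|\,|F|. \tag{6.5}$$

If $\eta_X>\eta_Y$, then $X\subset B_{2R}$ and
$$R(\eta_X-\eta_Y)\le\operatorname{dist}(X,Y)+|Y\cap B_{4R}|.$$
This is the Lipschitz bound when $Y\subset B_{4R}$; otherwise the right side exceeds $R$. Moreover,
$$\operatorname{dist}(X,Y)\,|F|\le\lambda\int_X\int_YG,\qquad \sum_X|F|\le2t^{1/q}.$$
These bounds and their symmetric versions show that the right side of (6.5) is at most $C\mathcal E(4R)/R$.

The summand on the left of (6.5) is nonnegative, and $\omega\uparrow1$ as $R\to\infty$. So $m_X=m_Y$ for almost every pair. Apply Lemma 6.1. ∎

### Conclusion

Put $M=u^{1/a}+v^{1/b}$. It scales as an inverse length, and $u^{q+1}+v^{p+1}\le M^n$. Call $x$ an *$L$-peak* if $M\le2M(x)$ on the ball $B_{L/M(x)}(x)$, which we call its ball.

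For every $y$ there is an $L$-peak $x$ with
$$M(x)\ge M(y),\qquad |x-y|\le2L/M(y). \tag{6.6}$$
This is the doubling argument of [PQS]. As long as the current point is not a peak, move to a point of its ball where $M$ is more than twice as large. The process stops because $M$ is locally bounded.

*Step 1. There is $L$ such that, for every solution that is not a bubble, the ball of every $L$-peak has defect at least $1/L$.*

Otherwise rescaling gives non-bubbles with $M_j(0)=1$, $M_j\le2$ on $B_j$, and $\mathcal D_j(B_j)<1/j$. A subsequence converges in $C^\infty_{\rm loc}$ to a solution.

Fix a line, and a regular value of the restriction of the limit $f$ to that line. Every bounded chord of this level is a limit of $f_j$-chords of the same level. The same holds for $g$. By Sard's theorem and Fatou's lemma, the limit has zero defect. It is a bubble by Lemma 6.1, which contradicts Proposition 5.1.

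*Step 2. Bounded solutions are bubbles.*

Suppose a bounded solution is not a bubble, and dilate so that $M\le1$. For $k=0,1,\dots$ in turn, choose a maximal family of $L$-peaks with $2^{-k-1}<M\le2^{-k}$ whose balls are disjoint from each other and from those already chosen. By maximality and (6.6), for every $y$ there is a chosen peak $x_i$ with
$$M(x_i)\ge M(y)/2,\qquad |y-x_i|\le5L/M(y).$$

If $y\in B_R$ and $M(y)\ge10L/R$, the ball of this $x_i$ lies in $B_{2R}$. By Step 1, at most $L\,\mathcal D(B_{2R})$ chosen balls lie in $B_{2R}$. So for $R\ge2$, Lemma 6.2 gives
$$\mathcal E(R)\le C+L\,\mathcal D(B_{2R})\int_{B_{3R}}\min\{1,5L/|y|\}^n\,dy\le C(1+\mathcal E(4R))^{\frac n{n+1}}\log R.$$

The growth exponent $\chi=\limsup_{R\to\infty}\log(1+\mathcal E(R))/\log R$ is at most $n$, and it satisfies $\chi\le\frac n{n+1}\chi$. So $\chi=0$. By Lemma 6.3 the solution is a bubble, a contradiction.

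*Step 3. All solutions are bubbles.*

Given any solution, rescale it around a $j$-peak so that $M_j(0)=1$ and $M_j\le2$ on $B_j$. A subsequence converges to a bounded solution, which is a bubble by Step 2. By Proposition 5.1, some rescaled solution is a bubble. Hence so is the original one.

Finally, an optimizer of (1.1) has one sign because $G>0$. By its Euler–Lagrange equation and Hang's regularity theorem, a multiple of it equals $v^p$ for a solution $(u,v)$. This proves Theorem 1. ∎

## 7. Proof of Theorem 3

We no longer assume $p\le q$. Put
$$\Phi_P(k)=\tfrac1P\big(|1+k|^P-1\big)-k.$$
This function is comparable to $k^2$ for $|k|\le1$ and to $|k|^P$ for $|k|\ge1$. It is therefore comparable to $|(1+k)^{[P/2]}-1|^2$ on $\mathbb R$.

Let $f_*=V^p/\|V^p\|_P$, and write a function of norm one as $f=f_*(1+k)$. Then
$$\int\Phi_P(k)\,d\nu=-\int k\,d\nu=1-\int f_*^{P-1}f,\qquad \delta(f)=1-\|T(1+k)\|_{L^Q(\mu)}\le-\int k\,d\nu.$$
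Since $\|k\|_{L^P(\nu)}=\|f-f_*\|_P\le2$, we also have $\|f-f_*\|_P^{\max\{2,P\}}\le C\int\Phi_P(k)\,d\nu$. By Theorem 1, the same statements hold at every element of $\mathcal M$. So both estimates of Theorem 3 follow once we prove
$$\delta(f)\ge c\,\xi(f),\qquad \xi(f):=1-\sup_{w\in\mathcal M}\int w^{[P-1]}f.$$

Suppose instead that $\delta/\xi\to0$ along a sequence of functions $f$. Since $\xi\le1$, we have $\delta\to0$. Lions' theorem then gives $\xi\to0$.

The supremum defining $\xi$ is attained, because $V_{t,z}\rightharpoonup0$ in $L^{p+1}$ when $(t,z)$ leaves compact sets. Applying a symmetry, we may assume it is attained at $f_*$. Differentiating in $(t,z)$ gives
$$\int k\,k_i\,d\nu=0\qquad(0\le i\le n).$$
Also $\|k\|_{L^P(\nu)}\to0$.

Choose $1+h$ of norm one in $L^{Q'}(\mu)$ with $\int(1+h)\,T(1+k)\,d\mu=1-\delta$. Expanding,
$$\delta=\epsilon^2-\int h\,Tk\,d\mu,\qquad \epsilon^2:=\int\Phi_P(k)\,d\nu+\int\Phi_{Q'}(h)\,d\mu\ge\xi. \tag{7.1}$$
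By (2.5), $\int h\,Tk\,d\mu\to0$, so $\epsilon\to0$.

Fix a small $\eta>0$. Write $k=k'+k''$ with $k'=k1_{|k|\le\eta}$, and split $h$ likewise. Then
$$\int|k'|^t\,d\nu\le C\epsilon^2\quad(t\ge2),\qquad \int|k''|^s\,d\nu\le C_\eta\epsilon^2\quad(1\le s\le P).$$
The same bounds hold for $h$, with $Q'$ in place of $P$.

By interpolation, the form $\int h\,Tk\,d\mu$ is bounded on $L^t(\mu)\times L^s(\nu)$ for $(1/t,1/s)$ on the segment from $(0,1)$ to $(1/Q',1/P)$. Except at the first endpoint, $1/t+1/s>1$ on this segment. A point near the first endpoint gives $\int h'\,Tk''\,d\mu=o(\epsilon^2)$. The second endpoint gives $\int h''\,Tk''\,d\mu=o(\epsilon^2)$. Symmetrically, $\int h''\,Tk'\,d\mu=o(\epsilon^2)$.

The projection of $k'$ onto the span of $1,k_0,\dots,k_n$ is $O_\eta(\epsilon^2)$. This holds because these functions are bounded, $\int k\,d\nu=-\xi$, and $\|k''\|_{L^1(\nu)}\le C_\eta\epsilon^2$. Near zero, $\Phi_P(k)=k^2/(2p)+O(|k|^3)$ and $\Phi_{Q'}(h)=h^2/(2q)+O(|h|^3)$. Proposition 4.1 therefore gives
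$$\int h'\,Tk'\,d\mu\le\vartheta\Big(\frac{\|k'\|_2^2}{2p}+\frac{\|h'\|_2^2}{2q}\Big)+o(\epsilon^2)\le\vartheta(1+C\eta)\epsilon^2+o(\epsilon^2).$$
For small $\eta$, (7.1) now yields $\delta\ge c\epsilon^2\ge c\xi$, a contradiction.

It remains to show that the exponent is optimal. Let $\varphi_j\rightharpoonup0$ in $L^P$ with $\|\varphi_j\|_P=1$. Fix a small $\tau>0$ and let $f_j=c_j(f_*+\tau\varphi_j)$ have norm one. Along a subsequence $c_j\to c\ge\frac12$, and $\limsup\delta(f_j)\le1-c$.

Almost nearest points of $\mathcal M$ to $f_j$ stay in a compact set, so along a further subsequence they converge to some $w$. Weak lower semicontinuity gives $\|cf_*-w\|_P\le\liminf\|f_j-w\|_P$. Since $\|f_j-cf_*\|_P\to c\tau$, it follows that
$$\liminf\operatorname{dist}_{L^P}(f_j,\mathcal M)\ge\tau/4.$$
For $\varphi_j=f_*\operatorname{sgn}\sin(jx_1)$ we have $1-c=O(\tau^2)$. For $\varphi_j=f_*(\cdot-je_1)$ we have $1-c=O(\tau^P)$. So no exponent below $\max\{2,P\}$ is possible. ∎
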